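\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\epsilon}
\newcommand{\La}{\Lambda}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\newcommand{\dist}{\mathop{\mathrm{dist}}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\begin{center}
{\bf The NLS Cauchy problem of the anomalous waves\\ for a large number of random unstable modes:\\ probability of generation and onset of integrable turbulence}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Modulation instability (MI) turns a weakly perturbed background of the focusing Nonlinear Schr\"odinger (NLS) equation into anomalous (rogue) waves (AWs), and then into integrable turbulence. We study this transition for a periodic Gaussian noise of amplitude $\eps\to0$, when the number of unstable modes diverges faster than $\La=\log(1/\eps)$. We prove that: i) up to any fixed multiple of the time $\La$, the solution is uniformly close to an explicit random multi-breather; ii) the mean of $|u|^4$ over space and over $0\le t\le\tau\La$, $\tau>1/2$, tends to $2-\varkappa^2$, where $E(\varkappa)-(1-\varkappa^2)K(\varkappa)=1/(2\tau)$ and $K,E$ are the complete elliptic integrals; iii) the first AWs come in bursts at explicit times, and the probability of exceeding a level between $1+(m-1)\sqrt2$ and $1+m\sqrt2$ is then asymptotic to an explicit constant times $\La^{-m(m-1)/2}$.
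\end{abstract}

\section{Introduction}

The focusing NLS equation
\begin{equation}\label{nls}
iu_t+u_{xx}+2|u|^2u=0
\end{equation}
has the background solution $e^{2it}$, which is unstable to all wave numbers $0<|k|<2$. One unstable mode develops into an Akhmediev breather \cite{AEK}, and several modes into the multi-breathers of Its, Rybin and Sall \cite{IRS}.

For a fixed period, and hence a fixed number of unstable modes, Grinevich and Santini \cite{GS} expressed the leading order solution of the Cauchy problem through such breathers. They stated as their long-term aim a statistical theory for a large number of modes, giving the probability that MI generates a wave of anomalous amplitude at a given place and time. They also observed that their approximations lose accuracy as the number of modes grows.

The facts to be explained are known from the simulations of Agafontsev and Zakharov \cite{AZ,Ag}. When the background is perturbed by a weak noise in a long box, the mean of $|u|^4$ (the kurtosis) passes from $1$ to $2$ through damped oscillations. Two families of large waves appear during the first oscillations. At the maxima of the kurtosis there are many waves with $3\lesssim|u|^2\lesssim7$, whose crests are imaginary relative to the background. At the minima there are rare waves with $10\lesssim|u|^2\lesssim15$, whose crests are real.

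Soliton gas theory \cite{GAZ,CER,CE} addresses the final stationary state. Rigorous results are available for localized perturbations \cite{BM}, and for AW probabilities in the weakly nonlinear regime \cite{GGKS}. To our knowledge there is no analytic description of the transition itself. We obtain one in the limit of small noise, in three steps.

\textbf{Step 1. Reduction to the growing modes.} We justify the replacement of the solution by a multi-breather containing a diverging number of modes. The direct stability estimate loses an arbitrarily large power of $1/\eps$ on the times considered. We show that the random eigenfunctions of the Lax pair saturate, so that this loss does not occur.

\textbf{Step 2. The macroscopic law.} The logarithm of the degenerate $\theta$-function is governed by a variational problem of the type introduced by Lax and Levermore \cite{LL}. We solve this problem in elliptic integrals.

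\textbf{Step 3. The rare events.} At the beginning of the nonlinear stage the solution is governed by a Gaussian Hankel matrix. Large waves correspond to degenerations of this matrix, whose probabilities we compute. Hankel determinants also describe the fronts of deterministic oscillatory zones \cite{Kh,BT}, and breather collisions were proposed as a source of AWs in \cite{ASA}.

Section 2 states the results, and Section 3 collects classical facts on multi-breathers. Step 1 occupies Sections 4 and 5. Steps 2 and 3 are carried out in Sections 6 and 7.

\section{Results}

We consider the $L$-periodic solution of (\ref{nls}) with
\begin{equation}\label{data}
u(x,0)=1+\eps v(x),\qquad v(x)=\sum_{j\in\mathbb Z}c_je^{ik_jx},\qquad k_j=\frac{2\pi j}{L}.
\end{equation}
The $c_j$ are independent circular complex Gaussian variables with $\EE|c_j|^2=\frac{2\pi}{L}S(k_j)$. The spectral density $S\ge0$ is fixed, continuous, positive on $[-2,2]$, and decays faster than every power. All limits are taken in the regime
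\begin{equation}\label{regime}
\La=\log(1/\eps)\to\infty,\qquad L/\La\to\infty,\qquad L\le\La^A,
\end{equation}
with $A$ arbitrary but fixed. Thus the box is much longer than the times considered. The average over a period is denoted by $\langle\cdot\rangle$. The statements use the following objects.

\medskip\noindent
1. {\it The growing modes.} For $\phi\in(0,\pi/2)$ put $k=2\cos\phi$ and $\sigma=2\sin2\phi$. Let $N=\lfloor L/\pi\rfloor-1$, and let $\phi_j,\sigma_j$ correspond to $k_j$, $1\le j\le N$. Put
\[
\alpha_j=e^{-i\phi_j}\overline{c_j}-e^{i\phi_j}c_{-j},\qquad
z_j(x,t)=-\frac{i\eps\alpha_j}{k_j\sigma_j}\,e^{-ik_jx+\sigma_jt}.
\]
2. {\it The degenerate $\theta$-function.} Let $\nu$ be a complex distribution with finite support in $(0,\pi/2)$. Let $\hat\nu$ be the sum of $\nu$ and of the translate of $\bar\nu$ by $\pi$. Define
\begin{equation}\label{theta}
\Theta[\hat\nu]=\sum_{p\ge0}\frac1{p!}\int\prod_{a<b}\frac{\sin^2\frac{\varphi_a-\varphi_b}2}{\cos^2\frac{\varphi_a+\varphi_b}2}\prod_{a=1}^p\hat\nu(d\varphi_a),\qquad
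B[\nu]=\frac{\Theta[-e^{2i\varphi}\hat\nu]}{\Theta[\hat\nu]} .
\end{equation}
The sum is finite. The multi-breather attached to the data (\ref{data}) is
\[
U(x,t)=e^{2it}B\Big[\sum_{j=1}^Nz_j(x,t)\delta_{\phi_j}\Big].
\]
3. {\it The modulus.} We put $\varkappa(\tau)=1$ for $\tau\le1/2$. For $\tau>1/2$, $\varkappa(\tau)$ is the unique root in $(0,1)$ of
\begin{equation}\label{mod}
E(\varkappa)-(1-\varkappa^2)K(\varkappa)=\frac1{2\tau}.
\end{equation}
4. {\it The $m$-fold breathers of the most unstable mode.} Put $w=\tan(\phi-\pi/4)$. For $y=(y_0,\dots,y_{m-1})\in\CC^m$, let $\nu_y$ be the distribution supported at $w=0$ with $\nu_y(w^a)=y_a$, where $y_a=0$ for $a\ge m$. We write $\Theta(y)=\Theta[\hat\nu_y]$ and $B(y)=B[\nu_y]$. The function $B$ is rational in $y,\bar y$. For $m=1$,
\[
B(y)=\frac{1-2i\Re y-2|y|^2}{1+2\Re y+2|y|^2}.
\]
5. {\it The times of the bursts.} For $n=0,1,\dots$ and $s\in\RR$,
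\[
t_n(s)=\frac\La2+\frac{2n+1}8\log(8\La)-\frac14\log\frac{\sqrt\pi\,\big(S(\sqrt2)+S(-\sqrt2)\big)}4+\frac s2 .
\]
6. {\it The densities $p_{M,m}$.} Let $g_0,g_1,\dots$ be jointly circular Gaussian, with
\begin{equation}\label{cov}
\EE\, g_a\overline{g_b}=\frac1{\sqrt{2\pi}}\int_\RR\xi^{a+b}e^{-\xi^2/2}d\xi .
\end{equation}
For $M\ge0$ put $H_M(g)=(g_{a+b})_{0\le a,b<M}$ and
\begin{equation}\label{schur}
\tilde g_l=g_{2M+l}-(g_M,\dots,g_{2M-1})\,H_M(g)^{-1}(g_{M+l},\dots,g_{2M+l-1})^T .
\end{equation}
Given $g_0,\dots,g_{2M-1}$, the vector $(\tilde g_0,\dots,\tilde g_{m-1})$ is Gaussian, and its covariance has a constant positive determinant. It therefore has a bounded, continuous and positive density. We denote the value of this density at $(0,\dots,0,\eta)$ by $p_{M,m}(\eta)$. For example,
\[
p_{0,m}(\eta)=\frac{e^{-|\eta|^2/(m-1)!}}{\pi^m\,0!\,1!\cdots(m-1)!}.
\]

\begin{theorem}\label{T1}
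For every $T>0$ there is $c>0$ such that, for small $\eps$, with probability at least $1-e^{-\sqrt\La/2}$,
\[
|u(x,t)-U(x,t)|\le\eps^c\qquad\text{for all }x\text{ and all }0\le t\le T\La .
\]
\end{theorem}

\begin{theorem}\label{T2}
For every $\tau>0$, in probability,
\begin{equation}\label{law}
\frac1{\tau\La}\int_0^{\tau\La}\langle|u|^4\rangle\,dt\ \longrightarrow\ 2-\varkappa(\tau)^2 .
\end{equation}
\end{theorem}

The derivative of the left side of (\ref{mod}) with respect to $\varkappa^2$ is $K/2$. So (\ref{law}) says that the locally time averaged kurtosis equals $1$ for $\tau<1/2$, and for $\tau>1/2$ equals
\begin{equation}\label{local}
Q(\tau)=\varkappa^2+\frac{2E(\varkappa)}{K(\varkappa)}=2-\frac1{2\pi^2\tau^2}+O(\tau^{-3}).
\end{equation}
This law depends neither on $S$ nor on $L$. By conservation of energy, the same average of $|u_x|^2$ is $Q-1$.

\begin{theorem}\label{T3}
Fix integers $M\ge0$, $m\ge1$ and $s\in\RR$, and let $t=t_{2M+m-1}(s)$. Let $F$ be bounded and continuous on $\CC$. If $m\ge2$, assume that $F$ vanishes near the disc $|z|\le1+(m-1)\sqrt2$. Then, for every $x$,
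\begin{equation}\label{prob}
(8\La)^{\frac{m(m-1)}2}\,\EE F\big(e^{-2it}u(x,t)\big)\to e^{-2ms}\!\int_{\CC^m}\!F\big((-1)^MB(y)\big)\,p_{M,m}(e^{-s}y_{m-1})\,dy .
\end{equation}
If $1+(m-1)\sqrt2<h<1+m\sqrt2$, then (\ref{prob}) also holds for the indicator of $\{|z|>h\}$, with a finite positive limit $C_{M,m}(h,s)$. That is,
\[
\PP\big(|u(x,t)|>h\big)\sim C_{M,m}(h,s)\,(8\La)^{-m(m-1)/2}.
\]
At the times $t_n(s)$ with $n\notin\{m-1,m+1,m+3,\dots\}$ this probability is $O(\La^{-m(m+1)/2})$.
\end{theorem}

\begin{remark}
{\bf The two families of large waves.} The largest modulus of $B$ on $\CC^m$ is attained at the value $i^m(1+m\sqrt2)$. Hence at the times $t_0,t_2,\dots$ Akhmediev breathers appear with probability of order one, with crests $(-1)^Mi(1+\sqrt2)$ and intensity $5.83$. Halfway between them, with probability of order $1/\La$, double breathers appear, with crests up to $(-1)^{M+1}(1+2\sqrt2)$ and intensity up to $14.66$. The heights, phases and alternating signs agree with those reported in \cite{AZ}. The usual criterion $|u|^2>8$ requires $m\ge2$, in agreement with the absence of such waves at the first maximum of the kurtosis \cite{Ag}.
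\end{remark}

\begin{remark}
{\bf What is not proved.} Theorem \ref{T3} resolves any fixed number of oscillations, and Theorem \ref{T2} gives the mean about which the later ones take place. The $t^{-3/2}$ decay of their amplitude, observed in \cite{AZ}, is not established here.
\end{remark}

Below, $C,c>0$ do not depend on $\eps$ and may change from line to line. By (\ref{regime}), every power of $L$ or $N$ is at most $\La^C=\eps^{-o(1)}$.

\section{Multi-breathers and their eigenfunctions}

Equation (\ref{nls}) is the compatibility condition \cite{ZS} of $\psi_x={\cal U}\psi$ and $\psi_t={\cal V}\psi$, where
\[
{\cal U}=\begin{pmatrix}-i\lambda&iu\\ i\bar u&i\lambda\end{pmatrix},\qquad
{\cal V}=2\lambda\,{\cal U}+\begin{pmatrix}i|u|^2&-u_x\\ \bar u_x&-i|u|^2\end{pmatrix}.
\]
Taking Hermitian parts, we get
\begin{equation}\label{lip}
\big|\partial_x\log|\psi|\big|\le|\Im\lambda|,\qquad \big|\partial_t\log|\psi|\big|\le2|\Im\lambda|\,(2|\lambda|+|u|).
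\end{equation}
The spectral curve $\mu^2=\lambda^2+1$ of the background is parametrized by $\lambda=(\zeta-\zeta^{-1})/2$, $\mu=(\zeta+\zeta^{-1})/2$. Its sheets are exchanged by $\zeta\mapsto\zeta^*=-1/\zeta$. Given $\nu$, we look for a rational vector function satisfying
\begin{equation}\label{BA}
f(\zeta)=\binom1\zeta-\int\frac{\zeta\,(1+\eta^2)\,f(\eta^*)}{\zeta-\eta}\,\hat\nu(d\varphi),\qquad\eta=e^{i\varphi}.
\end{equation}
Let ${\sf J}=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The following facts are classical \cite{IRS,BBEIM}; we recall them in our normalization.

\begin{proposition}\label{P1}
(a) $\Theta[\hat\nu]>0$, and (\ref{BA}) has a unique solution. It satisfies $f_1(\infty)=B[\nu]$, $f_2'(0)=\overline{B[\nu]}$, and
\begin{equation}\label{sym}
f(-1/\bar\zeta)=\bar\zeta^{-1}{\sf J}\overline{f(\zeta)},\qquad\det\big(f(\zeta),f(\zeta^*)\big)=-2\mu .
\end{equation}
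In particular $|f(\zeta)|^2=1+\zeta^2$ for real $\zeta$.

(b) Replace $\nu$ by $e^{-ikx+\sigma t}\nu$. Then $e^{2it}B$ solves (\ref{nls}), the function
\[
\psi(\zeta)=e^{i\mu(x+2\lambda t)}\,{\rm diag}(e^{it},e^{-it})f(\zeta)
\]
solves its Lax pair, and $\partial_x^2\log\Theta=|B|^2-1$.

(c) If $\nu=\sum z_j\delta_{\phi_j}$, then $|B[\nu]|\le1+2\sum\sin\phi_j$. On $\CC^m$ one has $|B(y)|\le1+m\sqrt2$, and the value $i^m(1+m\sqrt2)$ is attained.
\end{proposition}

\begin{proof}
Evaluation of (\ref{BA}) at the points $\eta^*$, with derivatives if necessary, gives a finite linear system with kernel $1/(1+\eta\eta')$. By Cauchy's formula its determinant is $\Theta[\hat\nu]$, which is real. If it vanished, the homogeneous equation would have a scalar solution $f\not\equiv0$, vanishing at $0$ and bounded at $\infty$. The residues of $f(\zeta)\overline{f(\bar\zeta)}\zeta^{-2}$ at $\eta$ and $\eta^*$ cancel, so we would get $\int_\RR|f|^2\zeta^{-2}d\zeta=0$. Since $\Theta[0]=1$, it follows that $\Theta>0$.

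Cramer's rule gives $f_1(\infty)$ and $f_2'(0)$, and uniqueness gives the symmetry. The determinant in (\ref{sym}) has poles only at $0,\infty$, is odd under $*$, and behaves like $-\zeta$ at infinity. This proves (a). Part (b) is the standard property of Baker--Akhiezer functions.

For point masses the solution is, up to a constant phase, the iterated Darboux transform of the background at $\lambda=i\sin\phi_j$. Each step changes the potential by at most $2\Im\lambda$ \cite{CANB}. This gives the first bound in (c), and the second follows by confluence. Finally, consider
\[
f(\zeta)=\Big(\frac{2\zeta}{\zeta^2-i}\Big)^m{\rm diag}(i^m,1)\Big(\lambda+\frac{\sf J}{\sqrt2}\Big)^m\binom1\zeta .
\]
The matrix power has rank one modulo $(\zeta\mp e^{i\pi/4})^m$. So the polar parts of $f$ are those of scalar multiples of $f(\zeta^*)$. As $f$ has the symmetry (\ref{sym}), it solves (\ref{BA}) for some $\nu_y$, $y\in\CC^m$. Its first component tends to $i^m(1+m\sqrt2)$ at infinity.
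\end{proof}

\section{Saturation of the unstable eigenfunctions}

Fix $T\ge1$, and let $f,\psi$ correspond to $U$. The poles of $f$ are $\zeta_{\pm j}=\pm e^{i\phi_j}$, with residues $-\zeta_ad_af(\zeta_a^*)$, where $d_j=(1+\zeta_j^2)z_j$ and $d_{-j}=(1+\zeta_j^2)\bar z_j$. Put
\[
\rho_j(x,t)=|d_{\pm j}|\,|f(\zeta_{\pm j}^*)|^2=|d_j(0,0)|\,|\psi(\zeta_j^*)|^2 .
\]
We bound these quantities by averaging over one mode, in the spirit of Wegner \cite{W}.

\begin{lemma}\label{L1}
With probability at least $1-e^{-\sqrt\La/2}$, for all $j\le N$, all $x$ and $0\le t\le T\La$,
\begin{equation}\label{good}
\|v\|_{H^5}\le\La^C,\qquad|\alpha_j|\ge e^{-\sqrt\La},\qquad\rho_j(x,t)\le e^{\sqrt\La}.
\end{equation}
\end{lemma}

\begin{proof}
The first two bounds are elementary Gaussian estimates, since $\EE\|v\|^2_{H^5}\le CL$ and $\EE|\alpha_j|^2\ge c/L$. Let $D={\rm diag}(d_a)$, ${\cal C}=\big(1/(1+\zeta_a\zeta_b)\big)$, and let $X$ be the symmetric matrix $D(I+{\cal C}D)^{-1}$. By (\ref{BA}),
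\[
B=1-\sum_{a,b}X_{ab},\qquad \bar B=1-\sum_{a,b}\zeta_a^*X_{ab}\zeta_b^* .
\]
Hence $\partial B/\partial d_a=-f_1(\zeta_a^*)^2$ and $\partial\bar B/\partial d_a=-f_2(\zeta_a^*)^2$, so that
\[
\rho_j=|z_j|\big(|\partial_{z_j}B|+|\partial_{z_j}\bar B|\big).
\]
On any real line in the $z_j$-plane, $B$ is a ratio of quadratic polynomials bounded by $1+2N$. Its total variation is therefore at most $CN$. Integrating along horizontal and vertical lines against the Gaussian density of $z_j$, we obtain $\EE\rho_j\le CN$, whatever the variance of $z_j$. By (\ref{lip}), $\log\rho_j$ is Lipschitz in $(x,t)$ with constant $CN$. It remains to apply Markov's inequality on a grid of mesh $1/N$, which has at most $\La^C$ points.
\end{proof}

In the rest of this section and in the next we assume (\ref{good}); all estimates are then deterministic. Put $t_*=\La/4$. For a solution $q$ of (\ref{nls}) and fixed $x$, let $\Phi_q(\lambda)$ be the value at time $t$ of the solution of $\Phi_t={\cal V}\Phi$ with $\Phi|_{t_*}=I$. It is entire in $\lambda$ and has determinant one.

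\begin{lemma}\label{L2}
Uniformly in $x$, in $t_*\le t\le T\La$ and in $\lambda$ with $\dist(\lambda,[-i,i])\le2L^{-3}$,
\[
\|\Phi_U(\lambda)\|^2\le\eps^{-1+\frac1{4T}-o(1)} .
\]
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence of any sequence of realizations and points $(x,t)$. We may assume that $t/\La\to\tau$ and, after a translation, that $x=0$. We use the compactness theorem and Hartogs' lemma for subharmonic functions \cite[\S3.2]{Ho}. Let $\mathbb H$ be the upper half $\zeta$-plane, and let $\gamma_1,\gamma_2$ be the open arcs of the unit circle in its first and second quadrants.

Since $|d_j(0,0)|=\eps^{1+o(1)}$, the bounds (\ref{good}) give
\begin{equation}\label{latt}
|\psi(\zeta_j^*)|\le\eps^{-1/2-o(1)},\qquad|{\rm res}_{\zeta_j}\psi|\le\eps^{1/2-o(1)} .
\end{equation}
They also give $|f(\zeta)|\le e^{C\La}(1+|\zeta|)$ at distance at least $L^{-2}$ from the poles. The rational matrix $f(\zeta)f(\zeta^*)^T$ has simple poles on the unit circle with residues of norm $\rho_j$, fixed polar parts at $0,\infty$, and norm $2$ at $\zeta=1$. Together with (\ref{sym}) this yields, locally uniformly in $\mathbb H$ off the circle,
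\begin{equation}\label{prod}
2|\mu|\le|f(\zeta)|\,|f(\zeta^*)|\le e^{o(\La)} .
\end{equation}

{\it The limit and its symmetry.} Along a subsequence, $\La^{-1}\log|f|$ converges in $L^1_{loc}(\mathbb H\setminus\overline{\gamma_1})$ to a subharmonic function $F\le C$. By (\ref{prod}), $F(\zeta^*)=-F(\zeta)$ off the circle. So $F$ is bounded, and harmonic off the circle. Since $|f|^2=1+\zeta^2$ on $\RR$, the two-constants theorem and this antisymmetry show that $F\to0$ at $\RR\setminus\{0,\pm1\}$.

The Riesz measure of $F$ is carried by $\gamma_2$, which is fixed pointwise by $\zeta\mapsto1/\bar\zeta$. Thus $F(\zeta)-F(1/\bar\zeta)$ is harmonic across $\gamma_2$ and, by antisymmetry, across $\gamma_1$. It is bounded and has zero boundary values except at finitely many points, so it vanishes. Therefore $F(-\bar\zeta)=-F(\zeta)$, and $F=0$ on the imaginary axis. By the maximum principle, $F\le0$ in the second quadrant.

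{\it The sign of the growth rate.} The limit of $\La^{-1}\log|\psi|$ is
\[
V=F+\tau h,\qquad h=\Re(2i\lambda\mu)=-\tfrac12\big(|\zeta|^2+|\zeta|^{-2}\big)\sin(2\arg\zeta).
\]
Subtract from $\psi$ its polar parts at $\zeta_1,\dots,\zeta_N$. The result $\hat\psi$ is holomorphic in $\mathbb H$ and locally bounded by $e^{C\La}$. By (\ref{latt}), $\hat\psi-\psi\to0$ off the circle. Passing to the limit in $\La^{-1}\log^+|\hat\psi|$, we see that $\max(V,0)$ extends subharmonically to $\mathbb H$. In the first quadrant it is bounded and has zero boundary values except at finitely many points, so $V\le0$ there. By antisymmetry,
\begin{equation}\label{Vb}
0\le V\le\tau h\quad\text{in the second quadrant, off }\gamma_2 .
\end{equation}

{\it Saturation.} Near a point of $\gamma_2$, $\psi$ is a holomorphic function of $\mu$ bounded by $e^{C\La}$. On a smaller disc it differs by at most $1$ from its Taylor polynomial of some degree $O(\La)$. The points $\zeta_j^*$ are equally spaced in $\mu$, with step $\pi/L$. By the theorem of Coppersmith and Rivlin \cite{CR}, a polynomial of degree $d\le n$ which is bounded by $1$ at $n+1$ equally spaced points is bounded by $Ce^{Cd^2/n}$ between them. Since $\La^2/L=o(\La)$, (\ref{latt}) gives $|\psi|\le\eps^{-1/2-o(1)}$ on compact subsets of $\gamma_2$. By the two-constants theorem, $\limsup V\le1/2$ at each point of $\gamma_2$. At the ends of $\gamma_2$ we have $V\to0$, by (\ref{Vb}).

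{\it Conclusion.} At time $t_*$ we have $|d_a|\le\eps^{1/2-o(1)}$, so $f\to(1,\zeta)^T$ and $\La^{-1}\log|\psi|\to h/4$ off the circle. Write $\Phi_U=\Psi(t)\Psi(t_*)^{-1}$ with $\Psi=(\psi(\zeta),\psi(\zeta^*))$. For $\zeta$ in the second quadrant and off $\gamma_2$, (\ref{Vb}) gives
\[
\limsup\La^{-1}\log\|\Phi_U\|\le|V-h/4|\le\max\Big(\frac h4,\ \Big(1-\frac1{4T}\Big)V\Big).
\]
The upper limit of the right side at $\overline{\gamma_2}$ is at most $\frac12-\frac1{8T}$. The functions $\La^{-1}\log\|\Phi_U(\lambda)\|$ are subharmonic, symmetric under $\lambda\mapsto\bar\lambda$, and bounded above on each large circle. Hartogs' lemma completes the proof.
\end{proof}

\section{Removal of the stable and decaying modes}

Here we prove Theorem \ref{T1}. We compare entire fundamental solutions near the spectrum with Bloch solutions away from it, as in the robust transform of Bilman and Miller \cite{BiM}. We glue them by a $\bar\partial$-problem, as in \cite{MM}.

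\subsection{The linear stage}

The group generated by the linearization of the equation for $e^{-2it}u-1$ has norm at most $C(1+t)e^{2t}$ in the algebra $H^5$. By Duhamel's formula, for $t\le t_*$ the function $e^{-2it}u-1$ differs from the linear evolution of $\eps v$ by at most $\La^C\eps^2e^{4t}\le\La^C\eps$. With the same accuracy, expansion of (\ref{BA}) gives
\[
e^{-2it}U-1=-\sum_{j=1}^N2k_je^{i\phi_j}\Re z_j .
\]
By the choice of $z_j$, this is exactly the growing part of the modes $1\le|j|\le N$ in the linear evolution of $\eps v$. All other components have growth rate $O(L^{-1/2})$ at most. Hence
\begin{equation}\label{early}
\|u-U\|_{H^5}\le\eps^{1-o(1)},\qquad\|u-e^{2it}\|_{H^5}\le\eps^{1/2-o(1)},\qquad0\le t\le t_* .
\end{equation}

\subsection{The Bloch vectors}

Put $\Sigma=\RR\cup[-i,i]$, $d(\lambda)=L^3(1+|\lambda|)\dist(\lambda,\Sigma)$ and $\Omega=\{d\ge1\}$.

\begin{lemma}\label{L3}
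Let $q$ be $L$-periodic with $\|q\|_{C^4}\le b$, $b\ge2$. For $\lambda\in\Omega$ with $|\lambda|\ge(bL)^C$, the eigenvalues of the monodromy matrix over $[x,x+L]$ are off the unit circle. Up to $O(b^C|\lambda|^{-2})$, its eigenvectors are $(1,-\bar q(x)/2\lambda)^T$ and $(q(x)/2\lambda,1)^T$.
\end{lemma}

\begin{proof}
By symmetry assume $\Im\lambda>0$, so that $\Im\lambda\ge(2L^3|\lambda|)^{-1}$. The ratio $r=\psi_2/\psi_1$ satisfies
\begin{equation}\label{ric}
r'=i\bar q+2i\lambda r-iqr^2 .
\end{equation}
Let $r_4=-\bar q/2\lambda+\dots$ be its formal solution truncated after $\lambda^{-4}$. The difference $e=r-r_4$ satisfies
\[
e'=(2i\lambda-2iqr_4)e-iqe^2+O(b^C|\lambda|^{-4}).
\]
The coefficient of $e$ is $2i\lambda+i|q|^2/\lambda+O(b^C|\lambda|^{-2})$, and its real part is at most $-\Im\lambda$. So the disc $|e|\le|\lambda|^{-2}$ is forward invariant and contains a periodic solution. For this solution $\Re(\psi_1'/\psi_1)=\Re(-i\lambda+iqr)>0$. The other eigenvector is obtained from $\psi_1/\psi_2$, with the direction of $x$ reversed.
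\end{proof}

Fix $x$. For $q=u,U$, let $P_q(\lambda)$ be the spectral projection of the monodromy matrix at time $t_*$ for the eigenvalue of modulus greater than one. Put
\[
G=P_uP_U+(I-P_u)(I-P_U)=I+(P_u-P_U)(2P_U-I).
\]
This matrix maps the Bloch vectors of $U$ to those of $u$. We claim that $G$ is holomorphic on $\Omega$, and that there
\begin{equation}\label{G}
\|G-I\|\le\eps^{c}(1+|\lambda|)^{-1/2},\qquad\text{and}\quad\|G-I\|\le\eps^{1-o(1)}\ \text{ if }|\lambda|\le2 .
\end{equation}
Fix a small $\beta>0$. For $|\lambda|\ge\eps^{-\beta}$, Lemma \ref{L3} and (\ref{early}) give $\|G-I\|\le C/|\lambda|$. For $|\lambda|\le\eps^{-\beta}$, multiply the monodromy matrices by $e^{-L|\Im\mu|}$. That of the background then has norm at most $CL$. The moduli of its eigenvalues differ by at least $(L+L|\lambda|)^{-C}$, because $\dist(\lambda,\Sigma)^2\le2|\mu||\Im\mu|$. By Duhamel's formula, near the background the normalized monodromy matrix is a Lipschitz function of the potential, with constant $L^C$. So (\ref{early}) shows that the projections exist, and that $\|G-I\|\le\eps^{1-o(1)}(1+|\lambda|)^C$. This proves (\ref{G}).

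\subsection{The comparison}

Fix $t\in[t_*,T\La]$. Let $\chi=\min(1,\max(d-1,0))$ and
\[
R(\lambda)=\Phi_u\,\big(I+\chi(G-I)\big)\,\Phi_U^{-1}.
\]
We first check that $R$ is bounded, with constants that may depend on the smooth solution $u$. On $\{d\le2\}$ this follows from (\ref{lip}). On $\{d\ge2\}$ we apply Lemma \ref{L3} at all times between $t_*$ and $t$. The leading components of the two Bloch solutions have logarithmic time derivatives $\mp2i\lambda^2+O(1/\lambda)$. Since $G$ is diagonal with respect to the two Bloch bases, the exponentials cancel, and $R=I+O(1/\lambda)$ there.

Next, $\bar\partial R=RW$, where
\[
W=\Phi_U\big(I+\chi(G-I)\big)^{-1}(G-I)\,\Phi_U^{-1}\,\bar\partial\chi
\]
is supported in the layer $1\le d\le2$. Along $\RR$ we have $\|\Phi_U\|\le C$ in this layer, by (\ref{lip}) and $|U|\le1+2N$. Along $[-i,i]$ we use Lemma \ref{L2} and the second bound in (\ref{G}). In both cases
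\[
\|W\|\le\eps^c(1+|\lambda|)^{-1/2}|\nabla\chi| .
\]
The layer has thickness $O(L^{-3}(1+|\lambda|)^{-1})$, and $|\nabla\chi|\le CL^3(1+|\lambda|)$ on it. Hence the operator
\[
({\cal T}R)(\lambda)=\frac1\pi\iint\frac{R(\lambda')W(\lambda')}{\lambda-\lambda'}\,dA(\lambda')
\]
has norm at most $\La^C\eps^c$ on $L^\infty$, and ${\cal T}R\to0$ as $\lambda\to i\infty$. By Liouville's theorem $R=I+{\cal T}R$. After decreasing $c$, we conclude that $\|R-I\|\le\eps^c$ for all $\lambda$.

Finally take $\lambda=iY$ with $Y=\eps^{-2c/3}$. Conservation of mass and energy, with the Gagliardo--Nirenberg inequality, gives $\|q(t)\|_{H^1}\le\La^C$ for $q=u,U$. The disc $|r|\le\|q\|_\infty/Y$ is invariant for (\ref{ric}). So the growing Bloch vector at time $t$ is $(1,r_q)^T$, with $r_q$ in this disc and
\[
2Yr_q(x)=2Y\int_{-\infty}^xe^{-2Y(x-x')}(i\bar q-iqr_q^2)\,dx'=i\bar q(x)+O(\La^CY^{-1/2}).
\]
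The matrix $R(iY)$ maps $(1,r_U)^T$ to a multiple of $(1,r_u)^T$, so $|r_u-r_U|\le C\eps^c$. Therefore $|u-U|\le\La^C\eps^{c/3}$, and Theorem \ref{T1} is proved.\qed

\section{The kurtosis in terms of elliptic integrals}

Let $\Theta(x,t)$ be the denominator of $U$. It satisfies
\begin{equation}\label{vir}
\partial_t^2\log\Theta=4|U_x|^2-2|U|^4+2-\partial_x^2|U|^2 .
\end{equation}
Indeed, after applying $\partial_x^2$ this follows from $\partial_x^2\log\Theta=|U|^2-1$ and the local conservation of mass and momentum. The same holds when the $2N$ points $\zeta_a$ and their amplitudes are independent complex parameters, with $(U,\bar U)$ replaced by the corresponding solution of the complex NLS system. Both sides of (\ref{vir}) are power series without constant term in the exponentials $d_a$. For rationally independent wave numbers, $\partial_x$ is injective on such series. This proves (\ref{vir}) for generic parameters, and hence for all.

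Letting $t\to-\infty$, we find $\langle|U|^2\rangle=1$ and $\langle|U_x|^2-|U|^4\rangle=-1$. Therefore
\begin{equation}\label{vir2}
\frac{d^2}{dt^2}\langle\log\Theta\rangle=2\big(\langle|U|^4\rangle-1\big)\ge0 .
\end{equation}

\subsection{The variational problem}

Taking the supremum over positive measures $\rho$ on $(0,\pi/2)$, define
\[
{\cal F}(\tau)=\sup_\rho\Big[2\!\int\!(\tau\sigma-1)\,d\rho-2\!\iint\!{\cal G}\,d\rho\,d\rho\Big],\qquad{\cal G}(\phi,\phi')=\log\Big|\frac{\sin(\phi+\phi')}{\sin(\phi-\phi')}\Big| .
\]
In the variable $\xi=\cos2\phi$ we have $\sigma=2\sqrt{1-\xi^2}$, and $\cal G$ is a Green function. Namely, $\int{\cal G}(\xi,\xi')\varrho(\xi')d\xi'$ is the boundary value of the bounded harmonic function in $\Im\xi>0$ which vanishes on $\RR\setminus(-1,1)$ and has outward normal derivative $\pi\varrho$ on $(-1,1)$. In particular $\cal G$ is positive definite, and $\int{\cal G}\,d\xi'=\pi\sqrt{1-\xi^2}$. By concavity, $\rho$ is a maximizer as soon as
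\[
{\cal W}:=\tau\sigma-2\int{\cal G}\,d\rho\le1,\quad\text{with equality on the support of }\rho .
\]
For $\tau\le1/2$ this holds with $\rho=0$. For $\tau>1/2$ take
\begin{equation}\label{rho}
d\rho=\frac\tau\pi\sqrt{\frac{a^2-\xi^2}{1-\xi^2}}\;d\xi,\qquad|\xi|\le a=\sqrt{1-\varkappa^2}.
\end{equation}
Comparing normal derivatives, we get
\[
{\cal W}(\xi)=2\tau\Im\int_1^{\xi+i0}\Big(\sqrt{\frac{s^2-a^2}{s^2-1}}-1\Big)ds=2\tau\int_{\max(|\xi|,a)}^1\sqrt{\frac{s^2-a^2}{1-s^2}}\,ds .
\]
This function is largest on $[-a,a]$, where it equals $2\tau(E-a^2K)=1$ by (\ref{mod}). So (\ref{rho}) is the maximizer. The convex function $\cal F$ has the subgradient $2\int\sigma\,d\rho$, which is continuous in $\tau$. Hence
\begin{equation}\label{Fp}
{\cal F}'(\tau)=2\tau\big(1-\varkappa(\tau)^2\big).
\end{equation}

\subsection{The asymptotics of the $\theta$-function}

\begin{lemma}\label{L4}
For every real $\tau$, $\ \EE\,\big|\La^{-2}\log\Theta(x,\tau\La)-{\cal F}(\tau)\big|\to0$. The left side does not depend on $x$.
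\end{lemma}

\begin{proof}
The polynomial $\Theta$ has degree one in each $z_j$ and in each $\bar z_j$, and the $z_j$ are independent circular Gaussians. Thus $\EE\Theta=\sum_{I\subset\{1,\dots,N\}}\Gamma_I$, where by (\ref{theta})
\[
\Gamma_I=\prod_{j\in I}\frac{\EE|z_j|^2}{\sin^2\phi_j}\prod_{j<l\in I}\frac{\sin^4(\phi_j-\phi_l)}{\sin^4(\phi_j+\phi_l)} .
\]
Consequently
\[
\log\Gamma_I=2\La\sum_{j\in I}(\tau\sigma_j-1)-2\sum_{j\ne l\in I}{\cal G}(\phi_j,\phi_l)+O(|I|\log\La).
\]
For an upper bound, spread a mass $1/\La$ uniformly over an interval of length $L^{-3}$ around each $\phi_j$, $j\in I$. The self-energies and the smearing errors contribute $O(|I|\log\La)$. So, with $\eta=C\La^{-1}\log\La$,
\[
\log\Gamma_I\le\La^2(1-\eta)^2{\cal F}\Big(\frac\tau{1-\eta}\Big)-|I|\log N .
\]
Since $\sum_IN^{-|I|}\le e$, we get $\log\EE\Theta\le\La^2({\cal F}(\tau)+o(1))$.

For a lower bound, consider a nonnegative function $a_2|z|^2+2\Re(a_1z)+a_0$. It is a sum of squared moduli of affine holomorphic functions. By subharmonicity in $z$ and in $1/z$, the mean of its logarithm over a circle $|z|={\rm const}$ is at least $\max(\log a_0,\log a_2|z|^2)$. For $\Theta$, the coefficients $a_0,a_2$ are nonnegative and have the same form in the remaining variables. Iterating, we get $\EE\log\Theta\ge\log\Gamma_I-C|I|$ for every $I$.

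For $\tau\le1/2$ take $I=\emptyset$. Otherwise let $I$ consist of the modes nearest to the points that divide $\La\rho$ into unit masses. These points are $c/\La$-separated, while the modes near them have spacing $O(1/L)=o(1/\La)$. So the Riemann sums converge, and $\EE\log\Theta\ge\La^2({\cal F}(\tau)-o(1))$.

The variable $X=\log\Theta-\log\EE\Theta$ thus satisfies $\EE X\ge-o(\La^2)$ and $\EE X^+\le\EE e^X=1$. Hence $\EE|X|=o(\La^2)$.
\end{proof}

By Lemma \ref{L4} and (\ref{vir2}), the convex functions $\tau\mapsto\La^{-2}\langle\log\Theta(\cdot,\tau\La)\rangle$ converge pointwise in probability to the differentiable function $\cal F$. Their derivatives therefore converge as well. From (\ref{vir2}) and (\ref{Fp}),
\[
\frac1\La\int_0^{\tau\La}\big(\langle|U|^4\rangle-1\big)dt\to\tau(1-\varkappa^2).
\]
By Theorem \ref{T1} and $|U|\le1+2N$, we may replace $U$ by $u$. Theorem \ref{T2} is proved.\qed

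\section{The probability of the anomalous waves}

\subsection{Degenerations of Hankel matrices}

Fix $r$. For $y\in\CC^r$ and $0\le J\le r$ write
\[
H(y)=(y_{a+b})_{0\le a,b<r}=\begin{pmatrix}H_J&H'\\H'^T&H''\end{pmatrix},\qquad Z_J=\det H_J,\quad Z_0=1,
\]
where $H_J$ has size $J$. We say that a sequence of points $y$ {\it tends to} $(J,y')$, $y'\in\CC^{r-J}$, if
\begin{equation}\label{conv}
H_J^{-1}\to0,\qquad H_J^{-1}H'\to0,\qquad H''-H'^TH_J^{-1}H'\to H(y').
\end{equation}
The minors of $H(y)$, divided by $Z_J$, are up to sign the minors of the symmetric matrix with blocks $-H_J^{-1}$, $H_J^{-1}H'$ and $H''-H'^TH_J^{-1}H'$. So under (\ref{conv}) such a ratio tends to the corresponding minor of $H(y')$ if the minor contains the first $J$ rows and columns, and to zero otherwise.

\begin{lemma}\label{L5}
Every sequence in $\CC^r$ has a subsequence tending to some $(J,y')$. Whenever $y$ tends to $(J,y')$, there is a constant $C_J>0$ such that
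\[
|Z_J|^{-2}\Theta(y)\to C_J\Theta(y'),\qquad B(y)\to(-1)^JB(y').
\]
\end{lemma}

\begin{proof}
The matrix $H(y)$ represents the form $\nu_y(pq)$ on ${\cal A}=\CC[w]/(w^r)$. Its graph is a Lagrangian subspace of ${\cal A}\oplus{\cal A}^*$, invariant under multiplication by $w$. A subsequence of these graphs converges to a subspace with the same properties. The projection of the limit to $\cal A$ is an ideal $w^J{\cal A}$. The limit is then given by a symmetric form on this ideal for which multiplication by $w$ is symmetric, that is, by a matrix $H(y')$. In the corresponding chart of the Grassmannian, the convergence is (\ref{conv}).

Consider the term of (\ref{theta}) with $p$ points from $\nu_y$ and $q$ points from $\bar\nu_y$. Its kernel is $\Delta(w)^2\Delta(w')^2F_{p,q}(w;w')$, where $\Delta$ is the Vandermonde determinant and $F_{p,q}$ is analytic and symmetric in each group of variables. Expand $F_{p,q}$ in products of Schur polynomials $s_\alpha$. By Andr\'eief's identity, $\frac1{p!}\nu_y^{\otimes p}(\Delta^2s_\alpha)$ is the minor of $H(y)$ with rows $\alpha_i+p-i$ and columns $0,\dots,p-1$. Only finitely many of these are nonzero. Such a minor contains the first $J$ rows and columns exactly when $p\ge J$ and $\alpha$ has at most $p-J$ parts.

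Hence the limit of $|Z_J|^{-2}\Theta(y)$ is obtained by setting $J$ variables of each group equal to zero in $F_{p,q}$, and using $\nu_{y'}$ for the others. The two points $\pi/4$ and $5\pi/4$ together interact with any further point through the factor $\sin^2(\phi-\pi/4)/\sin^2(\phi+\pi/4)=w^2$. Therefore
\[
F_{J+p,J+q}(0,w;0,w')=F_{J,J}(0;0)\,F_{p,q}(w;w').
\]
This gives the first limit, with $C_J=F_{J,J}(0;0)$. In the numerator of $B$ each of the $2J$ frozen points carries the additional factor $-i$. Since $\Theta(y')>0$, the second limit follows.
\end{proof}

Call $J$ {\it $c$-dominant} if $|Z_J|$ is at least $c$ times the modulus of every minor of $H(y)$, including the empty minor $1$. The entries of the three matrices in (\ref{conv}) are then at most $1/c$. If $y'_{m'-1}$ is the last nonzero entry of $y'$, then $|B(y')|\le1+m'\sqrt2$ and $Z_{m'}(y')=\pm(y'_{m'-1})^{m'}\ne0$. So along a sequence tending to $(J,y')$, both $J$ and $J+m'$ are eventually $c$-dominant for some $c>0$. Arguing by contradiction, we obtain from Lemma \ref{L5}:
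\begin{itemize}
\item[(A)] $\Theta(y)\ge c>0$ on $\CC^r$.
\item[(B)] For $h>1+(m-1)\sqrt2$ there is $c>0$ such that, whenever $|B(y)|\ge h$, there are two $c$-dominant indices $J,J'$ with $J'-J\ge m$.
\end{itemize}

\subsection{Reduction to Gaussian moments}

Let $t=t_n(s)$, and put $y_a=\sum_jz_jw_j^a$ for $0\le a<r$, where $w_j=w(\phi_j)$.

\begin{lemma}\label{L6}
If $r\ge2n+2$ is fixed and large enough, then $e^{-2it}u(x,t)-B(y)\to0$, uniformly on the event (\ref{good}).
\end{lemma}

\begin{proof}
By Section 5 we may replace $u$ by $U$. Since $\sigma=2-4w^2/(1+w^2)$ and $|w|<1$, we have $|z_j|\le\La^Ce^{-\La w_j^2}$. Call a mode near if $|w_j|\le\varrho=\La^{-1/4}$, and far otherwise.

Expand $\Theta=\det(I+{\cal C}D)$ in principal minors. Take one with $p$ and $q$ near points on the two arcs, and $l$ far points. The kernel $1/(1+\zeta\zeta_b)$ is holomorphic and bounded in a fixed neighborhood of $\zeta=\pm e^{i\pi/4}$. Replace the near rows by their divided differences and apply Hadamard's inequality. This bounds the sum of all such terms by
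\[
\La^{C(p+q+l)}\,e^{-l\sqrt\La}\,(C\varrho)^{[p(p-1)+q(q-1)]/2}.
\]
So for a suitable fixed $p_0$, the terms with $l\ge1$ or $p+q>p_0$ contribute $o(1)$ in total.

In the remaining terms, replace the kernel of (\ref{theta}) by its Taylor polynomial of degree less than $r$ in each variable. The error is $O(\La^{Cp_0}\varrho^r)=o(1)$ for large $r$. The far modes change the moments by at most $\La^Ce^{-\sqrt\La}$, so up to $o(1)$ we obtain the terms of $\Theta(y)$ with $p+q\le p_0$. The other terms of $\Theta(y)$ are $o(1)$, because $|y_a|\le\La^C\varrho^a$ and their kernels vanish to order $p(p-1)+q(q-1)$.

Thus $\Theta-\Theta(y)\to0$, and the same holds for the numerators. We conclude by (A) and the boundedness of $B(y)$.
\end{proof}

Put $\delta=(8\La)^{-1/2}$, and define the circular Gaussian vector $g\in\CC^r$ by
\begin{equation}\label{scale}
y_a=e^s\delta^{a-n}g_a .
\end{equation}
At $w=0$ we have $|dk/dw|=\sqrt2$ and $k^2\sigma^2=8$, and $1/L=o(\delta)$. By Laplace's method, $\delta^{-a-b}\,\EE y_a\overline{y_b}$ is therefore the product of the right side of (\ref{cov}), up to $o(1)$, and of
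\[
\tfrac{\sqrt\pi}4\big(S(\sqrt2)+S(-\sqrt2)\big)\,\eps^2e^{4t}\delta=e^{2s}\delta^{-2n}.
\]
So the covariance of $g$ tends to the nondegenerate matrix (\ref{cov}). Its density converges locally uniformly, and is bounded by $Ce^{-c|g|^2}$.

\begin{lemma}\label{L7}
Let $D=|2J-n-1|$. For each $c>0$, the probability that $J$ is $c$-dominant is $O(\delta^{D(D-1)})$.
\end{lemma}

\begin{proof}
There is nothing to prove if $D=0$. Let $2J\le n$, and define $\tilde g_l$ by (\ref{schur}) with $M=J$. The first row of the Schur complement in (\ref{conv}) has entries $e^s\delta^{l+1-D}\tilde g_l$. Dominance thus requires $|\tilde g_l|\le C\delta^{D-1-l}$ for $0\le l<D$. These variables have a uniformly bounded joint density, and the bound follows.

Let $J\ge n+2$. Then $|Z_J|\le C(\delta|g|)^J$, so dominance requires $|g|\ge c/\delta$. This has probability $O(e^{-c\La})$.

It remains to treat $n+2\le2J\le2n+2$, where $D\le J$. Let $\xi\in\CC^J$ solve $H_J(g)\xi=e$, with $e=(0,\dots,0,1)^T$. The bound on the last column of $H_J(y)^{-1}$ gives $|\xi_{J-l}|\le C\delta^{D-l}$ for $1\le l\le D$. So it suffices to show that the marginal densities of $\xi$ are bounded. By the coarea formula, the density of $\xi$ is
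\[
\EE\Big[\,|\det H_J(g)|^2\;\boldsymbol\delta\big(H_J(g)\xi-e\big)\Big],
\]
where $\boldsymbol\delta$ is the Dirac mass on $\CC^J$. The transpose of the map $g\mapsto H_J(g)\xi$ is multiplication by the polynomial with coefficients $\xi$. It is injective for $\xi\neq0$, so by homogeneity the $J$ singular values are at least $c|\xi|$. Where $H_J(g)\xi=e$, we have $|\det H_J(g)|\le C|g|^{J-1}/|\xi|$ and $|g|\ge c/|\xi|$. The density is therefore at most
\[
C|\xi|^{-2J-2}e^{-c/|\xi|^2}\le C(1+|\xi|)^{-2J-2},
\]
and its marginals are bounded.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

The event excluded in Lemma \ref{L6} has probability smaller than every power of $\delta$, and $B$ is bounded on $\CC^r$. So it suffices to prove the assertions for $B(y)$.

Let $h>1+(m-1)\sqrt2$, and let $J,J'$ be as in (B). The integers $n+1-2J$ and $2J'-n-1$ have sum at least $2m$. One of them is at least $m+1$, unless
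\begin{equation}\label{centre}
n=2J+m-1,\qquad J'=J+m .
\end{equation}
By Lemma \ref{L7}, all pairs violating (\ref{centre}) together have probability $O(\delta^{m(m+1)})$. This proves the last assertion of the theorem.

Now let $n=2M+m-1$. The first row of the Schur complement of $H_M(y)$ begins with
\[
\eta_l=e^s\delta^{l+1-m}\tilde g_l,\qquad0\le l<m .
\]
If $|\eta|>R$ with $R$ large and fixed, then $M$ is not $c$-dominant. For $m\ge2$ this event therefore contributes $O(\delta^{m(m+1)})$ to $\EE F(B(y))$. For $m=1$ its probability tends to zero as $R\to\infty$, uniformly in $\eps$.

On $\{|\eta|\le R\}$ we use the coordinates $g'=(g_a)_{a<2M}$, $\eta$, and $g''=(g_a)_{a\ge2M+m}$. The change of variables is triangular, and
\[
dg=e^{-2ms}\,\delta^{m(m-1)}\,dg'\,d\eta\,dg'' .
\]
Fix $g',\eta,g''$ with $\det H_M(g')\ne0$, and let $\eps\to0$. Then $g$ converges to the point with $(\tilde g_0,\dots,\tilde g_{m-1})=(0,\dots,0,e^{-s}\eta_{m-1})$.

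We claim that $y$ tends to $(M,\eta)$, with $\eta$ extended by zeros. The first two limits in (\ref{conv}) follow from (\ref{scale}). Let $P$ be the monic polynomial of degree $M$ with $\nu_y(Pw^a)=0$ for $a<M$. Then $P\to w^M$. Moreover $\nu_y(Pw^{M+l})$ equals $\eta_l$ for $l<m$, and tends to zero for $l\ge m$. In the basis $1,\dots,w^{M-1},P,wP,\dots$, the off-diagonal block of the Hankel form is therefore bounded, and its lower block tends to $H(\eta)$. Since $H_M^{-1}\to0$ and this basis tends to the monomial one, the third limit follows.

By Lemma \ref{L5}, $B(y)\to(-1)^MB(\eta)$. The density of $g$ is at most $Ce^{-c|g'|^2-c|g''|^2}$. Dominated convergence gives
\[
\delta^{-m(m-1)}\EE\big[F(B(y));\,|\eta|\le R\big]\to e^{-2ms}\!\!\int_{|\eta|\le R}\!\!F\big((-1)^MB(\eta)\big)\,p_{M,m}(e^{-s}\eta_{m-1})\,d\eta .
\]
Letting $R\to\infty$ we obtain (\ref{prob}). For $m\ge2$ the limit does not depend on $R$ once $R$ is large, so it is finite.

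Finally, $|B|^2$ is a nonconstant real analytic function, so its level sets have measure zero. We may therefore pass to the indicator of $\{|z|>h\}$ by approximation from above and below. If $h<1+m\sqrt2$, the open set $\{|B|>h\}\subset\CC^m$ is not empty, by Proposition \ref{P1}(c). As $p_{M,m}>0$, the limit is positive.\qed

\begin{thebibliography}{99}\small
\bibitem{Ag} D. S. Agafontsev, Rogue waves from noise-induced modulational instability of a plane wave, arXiv:2606.01406.
\bibitem{AZ} D. S. Agafontsev, V. E. Zakharov, Integrable turbulence and formation of rogue waves, Nonlinearity 28 (2015), 2791.
\bibitem{AEK} N. N. Akhmediev, V. M. Eleonskii, N. E. Kulagin, Generation of periodic trains of picosecond pulses in an optical fiber: exact solutions, Sov. Phys. JETP 62 (1985), 894.
\bibitem{ASA} N. Akhmediev, J. M. Soto-Crespo, A. Ankiewicz, Extreme waves that appear from nowhere: on the nature of rogue waves, Phys. Lett. A 373 (2009), 2137.
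\bibitem{BBEIM} E. D. Belokolos, A. I. Bobenko, V. Z. Enolskii, A. R. Its, V. B. Matveev, Algebro-Geometric Approach to Nonlinear Integrable Equations, Springer, 1994.
\bibitem{BT} M. Bertola, A. Tovbis, Universality in the profile of the semiclassical limit solutions to the focusing nonlinear Schr\"odinger equation at the first breaking curve, Int. Math. Res. Not. (2010), 2119.
\bibitem{BiM} D. Bilman, P. D. Miller, A robust inverse scattering transform for the focusing nonlinear Schr\"odinger equation, Comm. Pure Appl. Math. 72 (2019), 1722.
\bibitem{BM} G. Biondini, D. Mantzavinos, Long-time asymptotics for the focusing nonlinear Schr\"odinger equation with nonzero boundary conditions at infinity and asymptotic stage of modulational instability, Comm. Pure Appl. Math. 70 (2017), 2300.
\bibitem{CANB} S. A. Chin, O. A. Ashour, S. N. Nikoli\'c, M. R. Beli\'c, Peak-height formula for higher-order breathers of the nonlinear Schr\"odinger equation on non-uniform backgrounds, arXiv:1611.02753.
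\bibitem{CE} T. Congy, G. A. El, Soliton gas resolution and statistics of random wave fields in semiclassical integrable turbulence, arXiv:2605.06306.
\bibitem{CER} T. Congy, G. A. El, G. Roberti, A. Tovbis, S. Randoux, P. Suret, Statistics of extreme events in integrable turbulence, arXiv:2307.08884.
\bibitem{CR} D. Coppersmith, T. J. Rivlin, The growth of polynomials bounded at equally spaced points, SIAM J. Math. Anal. 23 (1992), 970.
\bibitem{GGKS} M. A. Garrido, R. Grande, K. M. Kurianski, G. Staffilani, Large deviations principle for the cubic NLS equation, Comm. Pure Appl. Math. 76 (2023), 4087.
\bibitem{GAZ} A. Gelash, D. Agafontsev, V. Zakharov, G. El, S. Randoux, P. Suret, Bound state soliton gas dynamics underlying the spontaneous modulational instability, Phys. Rev. Lett. 123 (2019), 234102.
\bibitem{GS} P. G. Grinevich, P. M. Santini, The finite gap method and the periodic NLS Cauchy problem of the anomalous waves, for a finite number of unstable modes, Russian Math. Surveys 74 (2019), 211; arXiv:1810.09247.
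\bibitem{Ho} L. H\"ormander, Notions of Convexity, Birkh\"auser, 1994.
\bibitem{IRS} A. R. Its, A. V. Rybin, M. A. Sall, Exact integration of nonlinear Schr\"odinger equation, Theor. Math. Phys. 74 (1988), 20.
\bibitem{Kh} E. Ya. Khruslov, Asymptotics of the solution of the Cauchy problem for the Korteweg--de Vries equation with initial data of step type, Math. USSR Sb. 28 (1976), 229.
\bibitem{LL} P. D. Lax, C. D. Levermore, The small dispersion limit of the Korteweg--de Vries equation I, Comm. Pure Appl. Math. 36 (1983), 253.
\bibitem{MM} K. T.-R. McLaughlin, P. D. Miller, The $\bar\partial$ steepest descent method and the asymptotic behavior of polynomials orthogonal on the unit circle with fixed and exponentially varying nonanalytic weights, Int. Math. Res. Pap. (2006), 48673.
\bibitem{W} F. Wegner, Bounds on the density of states in disordered systems, Z. Phys. B 44 (1981), 9.
\bibitem{ZS} V. E. Zakharov, A. B. Shabat, Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media, Sov. Phys. JETP 34 (1972), 62.
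\end{thebibliography}

\end{document}
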